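\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Gm{\mathbb G_m}
\newcommand\gS{\mathfrak S}
\newcommand\gM{\mathfrak M}
\newcommand\gn{\mathfrak n}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\OEE{\mathcal O_{\mathcal E}}
\newcommand\bW{\breve W}
\newcommand\Dst{D_{\mathrm{st}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\title{A non-abelian explicit reciprocity law\\ for semi-stable representations}
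\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The formulas of Br\"uckner--Vostokov, Abrashkin and Tavares Ribeiro compute the Galois action on the division points of a formal group when this action is abelian. We prove a reciprocity law in which it need not be. A uniformizer of a $p$-adic field and a root of unity $\zeta$ of order prime to $p$ determine a conjugacy class of the absolute Galois group, which lifts an Artin symbol. We show that on any semi-stable representation these classes act through the values $A(\zeta)$ of a single matrix of polynomials, whose value at $0$ is the crystalline Frobenius. There is no condition on $p$, on the ramification or on the size of the weights. Conversely, a semisimple representation whose traces obey such a law is potentially semi-stable. We deduce that, in small weights, the trace of the crystalline Frobenius is a finite average of Galois traces.
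\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

\subsection{Explicit reciprocity laws}

Throughout, $p$ is any prime and $K/\Q_p$ is a finite extension, with absolute Galois group $G_K$, ramification index $e$ and residue field $k$ of order $q=p^f$. Put $W=W(k)$ and $K_0=W[1/p]$. We normalize the reciprocity map $r_K:K^*\to G_K^{\rm ab}$ so that uniformizers go to arithmetic Frobenius elements.

An explicit reciprocity law computes the action of $r_K(\alpha)$ on a concrete Galois module. The theorems of Dwork and of Lubin and Tate do this for roots of unity and for the torsion of Lubin--Tate groups, and the Br\"uckner--Vostokov formula does it for radicals (see \cite{FV}). For a formal group of finite height over $W$ whose $p^N$-torsion is rational over $K$, with $p$ odd, Abrashkin \cite{Ab} computed the action on $p^N$-division points when $\mu_{p^N}\subset K$. Tavares Ribeiro \cite{TR} removed the condition on roots of unity.

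The rationality of the torsion is a hypothesis of another kind, since it is what makes the Galois action abelian. Without it, $r_K(\alpha)$ does not act at all. The same difficulty arises for the Tate module of a general formal group, and for the \'etale cohomology of a variety. A reciprocity law for such modules has to do two things: name enough elements of $G_K$, and give a formula for their action. The non-abelian reciprocity maps of Koch--de Shalit \cite{KdS} and Fesenko \cite{Fe} describe Galois groups by means of fields of norms, but to our knowledge they have not led to such formulas. We obtain one for all semi-stable representations, and we show that it essentially characterizes them.

\subsection{Frobenius classes}

Choose a uniformizer $\pi$ of $K$, with minimal polynomial $E(u)$ over $K_0$, and let $K_\pi$ be generated by a compatible system of $p$-power roots of $\pi$. The field of norms identifies $G_\pi=\Gal(\overline K/K_\pi)$ with the absolute Galois group of $k((u))$. By a theorem of Katz and Gabber, this group is canonically a retract of the fundamental group of $\Gm=\Spec k[u,u^{-1}]$. So there is a homomorphism
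$$\kappa:\pi_1(\Gm)\longrightarrow G_\pi\subset G_K .$$
Let $\bW=W(\overline k)$, with Frobenius $\sigma$. For $n\ge1$, let $U_n\subset\bW$ be the group of $(q^n-1)$-th roots of unity and let $K_n=K(U_n)$. An element $\zeta\in U_n$ is an $\mathbb F_{q^n}$-point of $\Gm$. We denote by $F_{n,\zeta}$ the image under $\kappa$ of its geometric Frobenius. The conjugacy class of $F_{n,\zeta}$ in $G_K$ depends only on $\pi$, $n$ and $\zeta$.

\begin{prop}\label{classes}
\begin{enumerate}
\item The image of $F_{n,\zeta}$ in $G_K^{\rm ab}$ is $r_K\big(N_{K_n/K}(1-\zeta/\pi)\big)$.
\item Let $K'/K$ be a finite Galois extension. If it is linearly disjoint from $K_\pi$, every conjugacy class of $\Gal(K'/K)$ is the image of some $F_{n,\zeta}$. For any given $K'$, this disjointness holds for a suitable uniformizer after an unramified base change of degree prime to $[K':K]$.
\end{enumerate}
\end{prop}

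\subsection{The explicit formula}

Let $\varphi$ act on $W[u]$ by $\sigma$ on $W$ and by $\varphi(u)=u^p$. For a square matrix $A$ put
$$A^{(n)}=A\,\varphi(A)\cdots\varphi^{fn-1}(A).$$
The \emph{weights} of a semi-stable representation are the jumps of its Hodge filtration, so that $\Q_p(-1)$ has weight $1$. A Tate twist makes them non-negative.

\begin{thm}\label{main}
Let $T$ be a $G_K$-stable lattice in a semi-stable representation $V$ of dimension $d$, with weights in $[0,h]$. There is a free $W[u]$-module $P(T)$ of rank $d$ with a semi-linear map $\varphi$, functorial in $T$ and compatible with tensor products, whose matrix $A\in M_d(W[u])$ in any basis has the following properties.
\begin{enumerate}
\item The matrix $E^hA^{-1}$ has entries in $W[u]$, and $W[[u]]\otimes P(T)$ is the Breuil--Kisin module of $T$. In particular $A(0)$ is a matrix of $\varphi$ on $\Dst(V)$.
\item For all $n\geq 1$ and $\zeta\in U_n$ there is an isomorphism, functorial in $T$,
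$$T\simeq\{y\in\bW^d\ :\ A(\zeta)\sigma(y)=y\}$$
under which $F_{n,\zeta}$ acts by $A^{(n)}(\zeta)$. In particular
$$\det(X-F_{n,\zeta}\mid V)=\det\big(X-A^{(n)}(\zeta)\big).$$
\end{enumerate}
\end{thm}

For example, take $K=\Q_p$ and $\pi=-p$, and let $V$ be the $H^1$ of an elliptic curve with good supersingular reduction and trace of Frobenius $a_p$. We show that $F_{n,\zeta}$ has the characteristic polynomial of
\begin{equation}\label{ell}
\begin{pmatrix}a_p&\zeta+p\\-1&0\end{pmatrix}
\begin{pmatrix}a_p&\zeta^p+p\\-1&0\end{pmatrix}\cdots
\begin{pmatrix}a_p&\zeta^{p^{n-1}}+p\\-1&0\end{pmatrix}.
\end{equation}
In general the action of $F_{n,\zeta}$ is computed from the Breuil--Kisin module by a convergent sequence of residues (Proposition \ref{residue}). For a formal group of finite height over $\cO_K$, the theorem gives the action on division points with no hypothesis on the torsion, and it gives the Hilbert symbol when the torsion is rational (Corollary \ref{formal}). Its input is a Breuil--Kisin module, whereas the formulas of \cite{Ab,TR} are written in terms of logarithms.

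\subsection{The converse}

By a theorem of Tate \cite[Chapter III, Appendix]{Se}, a semisimple abelian representation is Hodge--Tate if and only if it is locally algebraic, that is, if and only if the action of $r_K(\alpha)$ is an algebraic function of $\alpha$ near $1$. The classes $F_{n,\zeta}$ allow a non-abelian statement of the same type.

\begin{thm}\label{converse}
For a semisimple $p$-adic representation $V$ of $G_K$ of dimension $d$, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $V$ becomes semi-stable over $K(\pi^{1/m})$ for some $m\ge1$.
\item[(b)] There is a matrix $A\in\GL_d(K_0(u))$ such that $\Tr(F_{n,\zeta}\mid V)=\Tr A^{(n)}(\zeta)$ for all $n$ and all $\zeta\in U_n$ outside a finite set independent of $n$.
\end{enumerate}
If $V$ is semi-stable over $K$, and $A$ is any matrix as in (b) which is defined and invertible at $u=0$, then $A^{(1)}(0)$ has the characteristic polynomial of $\varphi^f$ on $\Dst(V)$.
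\end{thm}

With the $p$-adic monodromy theorem \cite{Be}, it follows that a semisimple representation is de Rham if and only if it satisfies (b) over some finite extension of $K$. This criterion involves only the character of $V$.

The proof rests on a local result, Theorem \ref{mero}, which implies that \emph{every representation of $G_K$ of finite height along $K_\pi$ is potentially semi-stable}. Gao \cite{Ga} proved this when the cokernel of Frobenius is killed by a power of $E$. The case of an arbitrary cokernel is raised in \cite[Remark 1.1.18]{Ga}, as the analogue of the situation studied by Wach \cite{Wa} for the cyclotomic tower.

\subsection{A trace formula}

For a $p$-adic representation $V$ of $G_K$, consider the averages
$$S_n(V)=\frac1{q^n-1}\sum_{\zeta\in U_n}\Tr(F_{n,\zeta}\mid V).$$

\begin{thm}\label{trace}
Let $V$ be semi-stable of dimension $d$, with weights in $[0,h]$.
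\begin{enumerate}
\item The series $\exp\big(-\sum_{n\ge1}S_n(V)X^n/n\big)$ is a polynomial of degree at most $d\big(1+\lfloor\frac{eh}{p-1}\rfloor\big)$, divisible by $\det(1-X\varphi^f\mid\Dst(V))$.
\item If $eh<p-1$, then $\Tr(\varphi^{fn}\mid\Dst(V))=S_n(V)$ for all $n\ge1$.
\end{enumerate}
\end{thm}

Combining this with the crystalline comparison theorem and the crystalline Lefschetz formula, we can count points with $p$-adic \'etale cohomology at $p$. If $\mathcal X$ is proper and smooth over $\cO_K$ and $e\dim\mathcal X_K<p-1$, then
$$\#\mathcal X(\mathbb F_{q^n})=\frac1{q^n-1}\sum_{\zeta\in U_n}\sum_i(-1)^i\Tr\big(F_{n,\zeta}\mid H^i_{\text{\'et}}(\mathcal X_{\overline K},\Q_p)\big).$$

\subsection{The strategy}

The Breuil--Kisin module of $T$ lives on the open disc $|u|<1$. The Katz--Gabber extension of $T$ gives a $\varphi$-module on the rest of the projective line. We glue the two, and formal GAGA makes the result algebraic. Its fibres at roots of unity are Galois modules, while its fibre at $0$ is $\Dst(V)$. This proves Theorem \ref{main}. Tameness at infinity bounds the degrees of the entries of $A$, and Theorem \ref{trace} follows by the argument of Dwork's trace formula \cite{Dw}.

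For the converse, Chebotarev's theorem shows that the $\varphi$-module of $V$ has a meromorphic matrix. As in \cite{Ga}, the action of $G_K$ provides a connection near the boundary of the disc, which is propagated inwards by Frobenius. The new difficulty is that nothing is known about the singularities of Frobenius. We show by counting that the poles of the connection do not accumulate at $0$, and then use its solutions to move all the singularities to the roots of one Eisenstein polynomial.

Some of the tools have close relatives elsewhere. Polynomial forms of Breuil--Kisin modules have been constructed in special cases in order to compute deformation rings and reductions \cite{LLLM,BL}. The normal form of Paragraph \ref{secres} is akin to the one in Abrashkin's nilpotent Artin--Schreier theory \cite{Ab2}. That a Mahler equation forces a compatible connection to be regular singular is familiar from \cite{SS}. Finally, Efimov \cite{Ef} has studied a distinguished Frobenius element of $G_K$ attached to a uniformizer, defined through Hahn--Witt series, and has computed its image in $G_K^{\rm ab}$.

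\subsection{Organization of the paper}

Section 1 concerns arbitrary representations. It constructs the classes $F_{n,\zeta}$ and computes their action by residues. Section 2 contains the proof of Theorem \ref{main} and its application to formal groups, followed by the proofs of Theorems \ref{trace} and \ref{converse}.

\section{$\varphi$-modules and Frobenius classes}

\subsection{Notation}

Fix $\pi_0=\pi$ and $\pi_{j+1}^p=\pi_j$, so that $K_\pi=\bigcup_jK(\pi_j)$. All such systems are conjugate under $G_K$. The Galois closure of $K_\pi$ is the false Tate curve extension $L=K_\pi(\mu_{p^\infty})$. The group $\Gal(L/K)$ is open in the affine group $\Z_p\rtimes\Z_p^*$, and $\Gal(L/K_\pi)$ is its intersection with $\Z_p^*$. The valuation $v_p$ satisfies $v_p(p)=1$.

Put $\gS=W[[u]]$ and $\cF=\operatorname{Frac}\gS$. Let $\OEE$ be the $p$-adic completion of $\gS[1/u]$, which is also the completion of the discrete valuation ring $\gS_{(p)}$, and put $\cE=\OEE[1/p]$. Let $\cE^\dagger\subset\cE$ be the subfield of overconvergent series and $\cR$ the Robba ring. We write $\cE_v$ for the field $\cE$ formed with another variable $v$, always with $\varphi(v)=v^p$.

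The matrix $A$ of a $\varphi$-module in a basis $\varepsilon=(\varepsilon_1,\dots,\varepsilon_d)$ is defined by $\varphi(\varepsilon)=\varepsilon A$. The \emph{cokernel} of a $\varphi$-module $M$ is that of the linearization $\varphi^*M\to M$. All $\Z_p$-representations and lisse $\Z_p$-sheaves are free of finite rank.

\subsection{\'Etale $\varphi$-modules}\label{secetale}

Let $R$ be $\OEE$, or the ring of Witt vectors of an algebraic extension of $k$, or the $p$-adic completion of $W[u,1/g]$ with $g\notin pW[u]$. A finite projective $\varphi$-module over $R$ is \emph{\'etale} if its cokernel is zero. \'Etale $\varphi$-modules over $R$ are equivalent to lisse $\Z_p$-sheaves on $\Spec R/p$, compatibly with tensor products and with $\varphi$-equivariant base change (\cite[4.1.1]{Ka1}, \cite[A.1.2]{Fo}). We use the covariant equivalence. For a $\Z_p$-representation $T$ of $G_\pi$, we write $M(T)$ for the corresponding module over $\OEE$, and $M(V)=M(T)[1/p]$ if $V=T[1/p]$. A $\varphi$-module over $\cF$, $\cE^\dagger$ or $\cE$ is called \'etale if its extension to $\cE$ is of the form $M(V)$.

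We need two changes of the pair $(K,\pi)$.
\begin{enumerate}
\item[(T)] If $p\nmid m$, passing to $(K(\pi^{1/m}),\pi^{1/m})$ replaces $E(u)$ by $E(v^m)$ and $M(V)$ by $\cE_v\otimes_{\cE}M(V)$, where $u=v^m$.
\item[(W)] If $f\mid\ell$, passing to $(K(\pi_\ell),\pi_\ell)$ replaces $E(u)$ by $E(u^{p^\ell})$ and does not change the isomorphism class of $M(V)$. Indeed $G_\pi$ is unchanged, and the two embeddings of $\OEE$ in $W(\mathbb C_p^\flat)$ differ by $\varphi^\ell$.
\end{enumerate}

Say that $T$ has \emph{finite $E$-height} if $M(T)=\OEE\otimes\gM$ for a free $\varphi$-module $\gM$ over $\gS$ whose cokernel is killed by a power of $E$. We use the following results of Kisin \cite[1.3.13, 1.3.15, 2.1.5, 2.1.12, 2.1.15, 2.2.2]{Ki}.

\begin{thm}[Kisin]\label{kisin}
\begin{enumerate}
\item The module $\gM=\gM(T)$ is unique when it exists. It is functorial and compatible with tensor products. Its existence depends only on $T[1/p]$.
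\item A $G_K$-stable lattice $T$ in a semi-stable representation $V$ with weights in $[0,h]$ has finite $E$-height. The cokernel of $\gM(T)$ is killed by $E^h$, and $(\gM(T)/u)[1/p]\simeq\Dst(V)$ as $\varphi$-modules.
\item If the cokernel of $\gM(T)$ is killed by $E$, then $T[1/p]$ extends to a crystalline representation of $G_K$ with weights in $[0,1]$.
\item A finite free $\varphi$-module over the ring of analytic functions on the open unit disc, whose cokernel is killed by a power of $E$ and whose extension to $\cR$ is pure of slope $0$, comes by base change from some $\gM(T)$.
\end{enumerate}
\end{thm}

\subsection{Finite height}

For an \'etale $\varphi$-module $M$ over $\OEE$, let $M^+$ be the union of its finitely generated $\varphi$-stable $\gS$-submodules. The first part of the next lemma is due to Fontaine \cite[B.1.4]{Fo}.

\begin{lem}\label{plus}
\begin{enumerate}
\item The $\gS$-module $M^+$ is free, with a basis that extends to a basis of $M$.
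\item Let $N$ be an \'etale $\varphi$-module over $\cF$. Every $\varphi$-stable subspace of $\cE\otimes N$ is defined over $\cF$. The same holds for every morphism between two modules of this form.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in M$ and $px\in M^+$, then $x\in M^+$. So $M^+/p$ embeds in $M/p$. A basis of $M/p$ defines a $u$-adic valuation $\nu$, and there is a constant $c$ with $\nu(\varphi x)\le p\nu(x)+c$ for all $x$. Thus an element with bounded $\varphi$-orbit satisfies $\nu(x)\ge-c/(p-1)$. It follows that $M^+/p$ is finite free over $k[[u]]$, and its bases are linearly independent over $k((u))$. Lift such a basis to $M^+$. It extends to a basis of $M$, and it generates $M^+$ by $p$-adic approximation.

For the second part, choose a basis of $N$ spanning an \'etale $\OEE$-lattice. This is possible because $\cF$ is dense in $\cE$. The matrix of $\varphi$ then lies in $\GL_d(\gS_{(p)})$. Multiplying $\varphi$ by an element of $\gS\setminus p\gS$ changes neither the stable subspaces nor the \'etale property, so we may assume that this matrix has entries in $\gS$. Let $M'$ be a stable subspace and $M''$ the quotient, which is \'etale. The image of our basis generates a $\varphi$-stable $\gS$-module which spans $M''$. By the first part, its rank is $\dim_\cE M''$. Hence $\dim_\cF(N\cap M')=\dim_\cE M'$. For morphisms, apply this to their graphs.
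\end{proof}

One says that $T$, or $T[1/p]$, has \emph{finite height} if $M(T)^+$ has the same rank as $T$. In that case $M(T)=\OEE\otimes M(T)^+$.

\subsection{The Katz--Gabber extension}

Call a finite \'etale cover of $\Gm$ \emph{special} if it is tame at $\infty$ and its geometric monodromy group has a unique Sylow $p$-subgroup.

\begin{thm}[Katz--Gabber {\cite[1.4.1]{Ka3}}]\label{KG}
Restriction to $\Spec k((u))$ is an equivalence from special covers of $\Gm$ to finite \'etale covers of $\Spec k((u))$.
\end{thm}

The inverse functor defines the map $\kappa:\pi_1(\Gm)\to G_\pi$, which is the identity on the decomposition group at $0$. For a $\Z_p$-representation $T$ of $G_\pi$, the lisse sheaf $\kappa^*T$ is special modulo every power of $p$, and its restriction to $k((u))$ is $T$. Its formation commutes with finite extensions of $k$. In particular $F_{n,\zeta}$ is the element $F_{1,\zeta}$ attached to $(K_n,\pi)$.

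\begin{lem}\label{stalk}
Let $\mathcal G$ be the lisse sheaf on an open subset of the affine line which corresponds to a free \'etale $\varphi$-module with matrix $A$. Let $\zeta\in U_n$ reduce into this open subset. The stalk of $\mathcal G$ at $\zeta$ is $\{y\in\bW^d:A(\zeta)\sigma(y)=y\}$. It spans $\bW^d$, and the geometric Frobenius of $\mathbb F_{q^n}$ acts on it by $A^{(n)}(\zeta)$.
\end{lem}

\begin{proof}
Evaluation at $\zeta$ commutes with Frobenius, since $\sigma(\zeta)=\zeta^p$. So the stalk is the module of $\varphi$-invariants of the base change to $\bW$, which it spans. The arithmetic Frobenius acts on coordinates by $\sigma^{fn}$. Iterating the equation gives $y=A^{(n)}(\zeta)\sigma^{fn}(y)$.
\end{proof}

\subsubsection*{Proof of Proposition \ref{classes}}

Apply the reciprocity law of the global field $k(u)$ to $g=\prod_{i=0}^{n-1}(1-\overline\zeta^{q^i}/u)$, and take the image in $G_\pi^{\rm ab}$ under $\kappa$. The places of $\Gm$ contribute $F_{n,\zeta}^{-1}$. The place $\infty$ contributes nothing, because $g$ is a principal unit there and special covers are tame. Hence $F_{n,\zeta}=r_{k((u))}(g)$ in $G_\pi^{\rm ab}$.

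The elements $1-\sigma^{-j}(\zeta)/\pi_j$ are norm compatible in the tower $K_n(\pi_j)$, and they define the element $1-\overline\zeta/u$ of its field of norms. So $g$ corresponds to a norm compatible sequence in $K_\pi$ whose first term is $N_{K_n/K}(1-\zeta/\pi)$. The first assertion now follows from the compatibility of the field of norms with class field theory \cite{La}: the reciprocity image of a sequence $(x_j)$ maps to $r_K(x_0)$ in $G_K^{\rm ab}$.

If $K'$ is linearly disjoint from $K_\pi$, the map $\pi_1(\Gm)\to\Gal(K'/K)$ is onto, and Chebotarev's theorem applies. For general $K'$, let $n$ be prime to $[K':K]$ and put $K''=K'K_n(\mu_{p^\infty})$. The number of topological generators of $\Gal(K''/K_n)$ is bounded independently of $n$. So is the order of the kernel $H^1(\Gal(K''/K_n),\mu_p)$ of $K_n^*/p\to K''^*/p$. The uniformizers of $K_n$ represent at least $p^n$ classes in $K_n^*/p$. For large $n$, one of them, say $\varpi$, is therefore not a $p$-th power in $K''$. As $K''$ contains $\mu_{p^\infty}$, all the polynomials $X^{p^j}-\varpi$ are irreducible over $K''$. This gives the required disjointness. \qed

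\subsection{A residue formula}\label{secres}

Let $T$ be any $\Z_p$-representation of $G_\pi$, of rank $d$. We compute the action of $F_{n,\zeta}$ from $M(T)$. Replacing $K$ by $K_n$, we may assume $n=1$, so that $\zeta\in W$.

Inertia acts on the semisimplification of $T/p$ through a cyclic group of order prime to $p$. Let $m$ be a multiple of this order, still prime to $p$, and put $u=\zeta v^m$. Over $k((v))$, the module $T/p$ has a filtration with unramified graded pieces, and these pieces have constant Frobenius matrices. Lifting an adapted basis, we get a basis of $\cO_{\cE_v}\otimes M(T)$ in which the matrix of $\varphi$ is
\begin{equation}\label{prepared}
C+a,\qquad a=\sum_{j\in\Z}a_jv^j,\quad a_j\in\gn .
\end{equation}
Here $C\in\GL_d(W)$ is block diagonal, and $\gn\subset M_d(W)$ consists of the matrices which are strictly block upper triangular modulo $p$. Note that $\gn^d\subset pM_d(W)$.

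Write $[\ ]_{\le0}$ and $[\ ]_{>0}$ for the two parts of a Laurent series in $v$, and put $\varphi_C(y)=C\varphi(y)C^{-1}$. Starting from $x=b=0$, iterate the substitution
\begin{equation}\label{iteration}
\Theta=a+a\varphi(x)-xb,\qquad b\leftarrow[\Theta]_{\le0},\qquad x\leftarrow\sum_{i\ge0}\varphi_C^i\big([\Theta]_{>0}\,C^{-1}\big).
\end{equation}

\begin{prop}\label{residue}
For any basis as in \eqref{prepared}, the iteration converges, and it is stationary modulo $p^N$ after $dN$ steps. With $\Theta$ the limit, put
$$B=C+\Res_{v=0}\Big(\Theta\,\frac{dv}{v(1-v)}\Big)\in\GL_d(W).$$
Then $T\simeq\{y\in\bW^d:B\sigma(y)=y\}$, and $F_{1,\zeta}$ acts by $B\sigma(B)\cdots\sigma^{f-1}(B)$.
\end{prop}

\begin{proof}
The sum over $i$ converges $v$-adically. Multiplication by $C^{\pm1}$ on either side preserves every power $\gn^j$. So if two pairs $(x,b)$ with coefficients in $\gn$ agree modulo $\gn^j$, their images under \eqref{iteration} agree modulo $\gn^{j+1}$. This proves the convergence.

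The limit satisfies $b+xC-C\varphi(x)=\Theta$, which is the identity
$$(C+a)\,\varphi(1+x)=(1+x)(C+b).$$
Thus $C+b$ is another matrix of $\varphi$ on $\cO_{\cE_v}\otimes M(T)$. It is invertible over the $p$-adic completion of $W[1/v]$, so it defines a lisse sheaf $\mathcal G$ on $\Spec k[1/v]$. Modulo $p$, this sheaf is a successive extension of geometrically constant ones. Its geometric monodromy group is therefore pro-$p$, and its restriction to $\Gm$ is special.

The pull-back of $\kappa^*T$ under $u=\zeta v^m$ is special as well, and has the same restriction to $k((v))$. By Theorem \ref{KG} the two sheaves are isomorphic. Apply Lemma \ref{stalk} at $v=1$, where $C+b$ takes the value $B$.
\end{proof}

\paragraph{Remark}
For an extension of $\Z_p$ by $\Z_p$ one can take $m=1$ and $\Theta=a$. The differential form is $d\log\frac u{u-\zeta}$, and the proposition becomes Witt's residue formula. The later steps of the iteration are its non-commutative corrections.

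\paragraph{Example}
Let $K=\Q_p$, $\pi=-p$ and $a_p\in p\Z_p$, and consider the $\varphi$-module over $\gS$ with matrix
$$A=\begin{pmatrix}a_p&u+p\\-1&0\end{pmatrix}.$$
By Theorem \ref{kisin}, it comes from a crystalline representation with weights in $[0,1]$ whose Frobenius has characteristic polynomial $X^2-a_pX+p$. The weights are then $0$ and $1$. The polynomial is irreducible, so the filtered $\varphi$-module is generated by its Hodge line, and is determined by $a_p$. It is therefore that of $H^1$ of any elliptic curve with good supersingular reduction and trace $a_p$. Put $u=\zeta v^{p^2-1}$ and $g=\diag(v^{-1},v^{-p})$. Then
$$g^{-1}A\varphi(g)=\begin{pmatrix}0&\zeta\\-1&0\end{pmatrix}+\begin{pmatrix}a_pv^{1-p}&pv^{1-p^2}\\0&0\end{pmatrix}.$$
This has the form \eqref{prepared}, with a single block and no positive powers of $v$. So $x=0$ and $B=A(\zeta)$, which proves \eqref{ell}.

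\section{Semi-stable representations}

\subsection{The polynomial model}

Let $T$ be a $\Z_p$-representation of $G_\pi$. Let $R$ be the $p$-adic completion of $W[u,u^{-1}]$, and let $\mathcal M$ be the \'etale $\varphi$-module over $R$ attached to $\kappa^*T$. Then $\OEE\otimes_R\mathcal M=M(T)$.

\subsubsection{The lattice at infinity}\label{infinity}

Put $s=1/u$, and let $T_\infty$ be the restriction of $\kappa^*T$ to $k((s))$. It is tame, so inertia acts through a finite cyclic group of order $m$ prime to $p$. Put $s=w^m$. The action on $T_\infty$ factors through $\mu_m\rtimes\Gal(\overline k/k)$, where $\xi\in\mu_m$ sends $w$ to $\xi w$ and $\Gal(\overline k/k)$ fixes $w$.

The module $H=(\bW\otimes T_\infty)^{\Gal(\overline k/k)}$ is an \'etale $\varphi$-module over $W$. For $0\le j<m$, the part of $\bW\otimes T_\infty$ on which every $\xi\in\mu_m$ acts by $\xi^{-j}$ is stable under the diagonal action of $\Gal(\overline k/k)$. Hence $H=\bigoplus_j H_j$, and $\varphi$ maps $H_j$ onto $H_{pj\bmod m}$. Put
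$$\gM_\infty=\big(\bW[[w]]\otimes T_\infty\big)^{\mu_m\rtimes\Gal(\overline k/k)}=\bigoplus_{j=0}^{m-1}W[[s]]\,w^jH_j .$$
This is a free $\varphi$-module over $W[[s]]$, whose cokernel is killed by a power of $s$, and
$$\cO_{\cE_s}\otimes_{W[[s]]}\gM_\infty=\cO_{\cE_s}\otimes_R\mathcal M .$$
It is unchanged if $m$ is replaced by a multiple prime to $p$. It is an exact functor of $T$, and $\gM_\infty[1/s]$ is compatible with tensor products.

\subsubsection{Gluing}

\begin{prop}\label{glue}
Let $\gM$ be a free $\varphi$-module over $\gS$ with $\OEE\otimes\gM=M(T)$. There is a free $\varphi$-module $P$ over $W[u]$, functorial in $(T,\gM)$ and compatible with tensor products, such that
$$\gS\otimes P=\gM,\qquad R\otimes P=\mathcal M,\qquad W[[s]][1/s]\otimes P=\gM_\infty[1/s].$$
It has the same cokernel as $\gM$.
\end{prop}

\begin{proof}
Modulo $p^N$, the module $\mathcal M$ is a vector bundle on $\Gm$ over $W/p^N$. The modules $\gM$ and $\gM_\infty$ extend it to the formal neighbourhoods of $0$ and $\infty$. Formal gluing gives a vector bundle $\cV_N$ on $\mathbb P^1_{W/p^N}$. The map $\varphi$ is a finite flat endomorphism of $\mathbb P^1_W$ which respects the three pieces, so the three Frobenius maps glue to a map $\varphi^*\cV_N\to\cV_N$. These data are compatible as $N$ varies. By Grothendieck's existence theorem they come from a vector bundle $\cV$ on $\mathbb P^1_W$ and a map $\varphi^*\cV\to\cV$.

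Put $P=\Gamma(\mathbb A^1_W,\cV)$. It is finite projective over $W[u]$, hence free by Seshadri's theorem, and it has the three stated base changes.

The support of the cokernel of $\varphi^*\cV\to\cV$ is proper over $W$, and it meets the special fibre at most in $0$ and $\infty$. So it is finite over $W$, and the cokernel is the direct sum of its completions at these two points. These are the cokernels of $\gM$ and of $\gM_\infty$. The second is killed by a power of $s$, so it vanishes on $\mathbb A^1_W$.

The construction is functorial. For two pairs, the natural map from $\cV\otimes\cV'$ to the bundle of the tensor product is an isomorphism away from $s=0$, by the same argument on supports.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{glue} to $\gM=\gM(T)$, and call the result $P(T)$. The first assertion follows from Theorem \ref{kisin}. Since $R\otimes P(T)$ is the $\varphi$-module of $\kappa^*T$, the second follows from Lemma \ref{stalk}, once a path from the base point to $\zeta$ has been chosen. \qed

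\subsection{Formal groups}

Let $G$ be a formal group over $\cO_K$, of any dimension and of finite height $d$. Let $A_G\in M_d(W[u])$ be a matrix of $P((T_pG)^\vee)$.

Suppose for a moment that $G[p^N]$ is rational over $K$, and fix a basis of it. The sheaf $\kappa^*G[p^N]$ is then constant. The basis therefore gives the rows of a matrix $Y\in\GL_d((W/p^N)[u,u^{-1}])$ with $\varphi(Y)=YA_G$. This matrix plays the part of the approximated period matrix of \cite{TR}.

\begin{cor}\label{formal}
For every $\beta\in G(\mathfrak m_K)$ there is a row vector $b\in W[u]^d$ with the following properties, for all $N,n\ge1$ and $\zeta\in U_n$.
\begin{enumerate}
\item With no hypothesis on the torsion of $G$, the set of solutions of $[p^N]z=\beta$, with the action of $F_{n,\zeta}^{-1}$, is isomorphic to the set of rows $y\in(\bW/p^N)^d$ such that
$$\sigma(y)=yA_G(\zeta)+b(\zeta),$$
with the action of $\sigma^{fn}$.
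\item If $G[p^N]$ is rational over $K$ and $\alpha=N_{K_n/K}\big(\pi/(\pi-\zeta)\big)$, the Hilbert symbol $(\alpha,\beta)=r_K(\alpha)z-_Gz$ has coordinates
$$\Tr_{W(\mathbb F_{q^n})/\Z_p}\Big(\big(b\,\varphi(Y)^{-1}\big)(\zeta)\Big).$$
\end{enumerate}
\end{cor}

\begin{proof}
The Kummer class of $\beta$ defines an extension $T_\beta$ of $\Z_p$ by $T_pG$, which is crystalline \cite[3.10.1]{BK}. The solutions $z$ form the fibre of $T_\beta/p^N\to\Z/p^N$ over $1$. The dual $T$ of $T_\beta$ has weights in $[0,1]$, and sits in an exact sequence $0\to\Z_p\to T\to(T_pG)^\vee\to0$.

The image $\varepsilon_0\in\gM(T)$ of $1$ is fixed by $\varphi$ and is non-zero modulo $p$. It is non-zero modulo $(p,u)$, since otherwise its reduction modulo $p$ would be divisible by every power of $u$. Hence $\gM(T)/\gS\varepsilon_0$ is free, and by uniqueness it is $\gM((T_pG)^\vee)$. The sequence thus stays exact on each of the three pieces glued in Proposition \ref{glue}, and so it stays exact under $P$. Therefore $P(T)$ has a matrix
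$$A=\begin{pmatrix}1&b\\0&A_G\end{pmatrix}.$$
By Theorem \ref{main} and duality, $T_\beta/p^N$ is the module of rows $\tilde y$ modulo $p^N$ with $\sigma(\tilde y)=\tilde yA(\zeta)$, and $F_{n,\zeta}^{-1}$ acts by $\sigma^{fn}$. Taking $\tilde y=(1,y)$ gives the first assertion.

For the second, write $y=y'Y(\zeta)$. The equation becomes $\sigma(y')-y'=(b\,\varphi(Y)^{-1})(\zeta)$, so $\sigma^{fn}(y')-y'$ is the stated trace. By Proposition \ref{classes}, $F_{n,\zeta}^{-1}$ maps to $r_K(\alpha)$.
\end{proof}

\paragraph{Remark}
Every uniformizer $\alpha$ has the form $\pi/(\pi-1)$, with $\pi=\alpha/(\alpha-1)$. Uniformizers generate $K^*$. So the corollary determines the whole Hilbert symbol as $\pi$ varies.

\subsection{The trace formula}

\subsubsection{Degree bounds}

\begin{prop}\label{degrees}
In the situation of Theorem \ref{main}, there are a basis of $P(T)[1/p]$ over $K_0[u]$ and rational numbers $a_1,\dots,a_d\in[0,\frac{eh}{p-1}]$ such that, in this basis,
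$$\deg\big(A^{(n)}\big)_{ij}\le q^na_j-a_i\qquad\text{for all }n,i,j.$$
\end{prop}

\begin{proof}
We use the notation of Paragraph \ref{infinity}, and extend the degree to $K_0((w))$ by $\deg w=-1/m$. Take a basis $\eta$ of $H$ adapted to the grading, and let $\Lambda\in\GL_d(W)$ be its Frobenius matrix. A basis of $P(T)[1/p]$ has the form $\varepsilon=\eta Z$ with $Z\in\GL_d(K_0((w)))$. Let $a_j\in\frac1m\Z$ be the largest degree in the $j$-th column of $Z$. We have $\sum a_j\ge\deg\det Z$, and the right side does not depend on $\varepsilon$. Choose $\varepsilon$ with $\sum a_j$ minimal.

We claim that the leading coefficient vectors of the columns of $Z$ are linearly independent. The $j$-th one lies in $H_i[1/p]$ with $i\equiv-ma_j\pmod m$. So a linear relation would give a relation among columns whose degrees are congruent modulo $\Z$. We could then lower the largest of these degrees by an elementary column operation over $K_0[u]$, contrary to minimality.

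Write $u^a=\diag(u^{a_1},\dots,u^{a_d})$. The claim says that $Z^*=Zu^{-a}$ lies in $\GL_d(K_0[[w]])$. As $A=Z^{-1}\Lambda\varphi(Z)$, we get
$$u^aAu^{-pa}=(Z^*)^{-1}\Lambda\,\varphi(Z^*)\in\GL_d(K_0[[w]]).$$
Multiplying its Frobenius twists shows that $u^aA^{(n)}u^{-q^na}$ lies in the same group. This is the degree bound.

We also get $\deg A_{ij}\le pa_j-a_i$ and $\deg(A^{-1})_{ji}\le a_i-pa_j$. Take $j$ with $a_j$ minimal. Some $A_{ij}$ is a non-zero polynomial, so $pa_j\ge a_i\ge a_j$ and $a_j\ge0$. Now take $j$ with $a_j$ maximal. Some $E^h(A^{-1})_{ji}$ is a non-zero polynomial, so $pa_j\le eh+a_i\le eh+a_j$.
\end{proof}

\subsubsection{Proof of Theorem \ref{trace}}

Use the basis of Proposition \ref{degrees}. A change of basis by $g\in\GL_d(K_0[u])$ conjugates $A^{(n)}(\zeta)$ by $g(\zeta)$, for $\zeta\in U_n\cup\{0\}$. So Theorem \ref{main} shows that $S_n(V)$ is the average of the polynomial $\Tr A^{(n)}$ over $U_n$. This is the sum of its coefficients in the degrees divisible by $q^n-1$.

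The degree of $\Tr A^{(n)}$ is at most $(q^n-1)eh/(p-1)$. If $eh<p-1$, only the constant term contributes, and that term is $\Tr(\varphi^{fn}\mid\Dst(V))$. This proves the second assertion.

In general, let $\mathcal H$ be the space of rows $(x_1,\dots,x_d)\in K_0[u]^d$ with $\deg x_i\le a_i$. Its dimension is at most $d(1+\lfloor eh/(p-1)\rfloor)$. Put $\psi(\sum c_ju^j)=\sum c_{qj}u^j$ and $\Psi(x)=\psi(xA^{(1)})$. By the degree bound, $\Psi$ preserves $\mathcal H$. We have $\Psi^n(x)=\psi^n(xA^{(n)})$. In the basis of monomials, the diagonal entries of $\Psi^n$ are therefore the coefficients of $u^{j(q^n-1)}$ in $(A^{(n)})_{ii}$, for $0\le j\le a_i$. Hence $\Tr\Psi^n=S_n(V)$, and the series of the theorem is $\det(1-X\Psi)$. Finally, $x\mapsto x(0)$ maps $\mathcal H$ onto $K_0^d$ and carries $\Psi$ to right multiplication by $A^{(1)}(0)$. This gives the divisibility. \qed

\paragraph{Remark}
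The condition $eh<p-1$ cannot be weakened to $eh\le p-1$, even with other Galois elements. For $K=\Q_p$, the characters of $\Q_p$ and $\Q_p(1-p)$ are congruent modulo $p$, while their crystalline Frobenii are $1$ and $p^{p-1}$. So no $\Z_p$-linear combination of elements of $G_K$ gives both.

\subsection{Meromorphic representations}

\subsubsection{Statement of the theorem}

Call a $p$-adic representation $V$ of $G_\pi$ \emph{meromorphic} if $M(V)$ has a basis in which the matrix of $\varphi$ has entries in $\cF$. Representations of finite height and their Tate twists are meromorphic. By Lemma \ref{plus}, so are all subquotients of a meromorphic representation.

\begin{thm}\label{mero}
For a $p$-adic representation $V$ of $G_K$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $V$ becomes semi-stable over $K(\pi^{1/m})$ for some $m\ge1$.
\item[(ii)] Some Tate twist of $V|_{G_\pi}$ has finite height.
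\item[(iii)] $V|_{G_\pi}$ is meromorphic.
\end{enumerate}
\end{thm}

We recall the results needed in the proof. On \'etale $\varphi$-modules over $\cE^\dagger$, base change to $\cE$ is fully faithful \cite{Ts}, and so is base change to $\cR$ \cite[1.6.5]{Ke}. Put
$$\partial=u\frac d{du},\qquad\lambda=\prod_{j\ge0}\varphi^j\big(E/E(0)\big).$$

\begin{thm}[Gao--Poyeton, Gao]\label{gao}
Let $V$ be a $p$-adic representation of $G_K$.
\begin{enumerate}
\item The module $M(V)$ descends to an \'etale $\varphi$-module $M^\dagger(V)$ over $\cE^\dagger$. On $\cR[1/\lambda]\otimes M^\dagger(V)$ there is a differential operator $\nabla$ over $\partial$ with $\nabla\varphi=p\varphi\nabla$.
\item If a $G_K$-stable lattice of $V$ has finite $E$-height, then $V$ is semi-stable over $K(\pi_j)$ for some $j$.
\end{enumerate}
\end{thm}

The overconvergence is the main theorem of \cite{GP}. The operator $\nabla$ is, up to a constant, $\lambda^{-1}N_\nabla$, where $N_\nabla$ is given by \cite[Theorem 1.2.3]{Ga}. The second assertion is contained in \cite[Theorem 1.1.16]{Ga}.

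\subsubsection{Extending the connection}

Assume (iii). Let $\varepsilon$ be a basis of $M(V)$ with matrix $A\in\GL_d(\cF)$. Since $\cF\subset\cE^\dagger$, full faithfulness shows that $\varepsilon$ is a basis of $M^\dagger(V)$. Write $\nabla(\varepsilon)=\varepsilon\Omega$. The matrix $\Omega$ is meromorphic near the boundary of the open unit disc $\Delta$, and its poles there are among the zeros of $\lambda$. We have $\Omega A+\partial A=pA\varphi(\Omega)$. With $A_1=A^{(1)}$, this gives
\begin{equation}\label{mahler}
\Omega(u^q)=q^{-1}A_1(u)^{-1}\big(\Omega(u)A_1(u)+\partial A_1(u)\big).
\end{equation}

\begin{lem}\label{extend}
The matrix $\Omega$ is meromorphic on $\Delta$. At $0$ the connection is regular singular, and its exponents are rational with denominators prime to $p$.
\end{lem}

\begin{proof}
Suppose that $\Omega$ is meromorphic on $\rho<|u|<1$. Then so is the right side of \eqref{mahler}. It is invariant under $u\mapsto\xi u$ for $\xi\in\mu_q$, because this holds near the boundary. Hence $\Omega$ extends meromorphically to $\rho^q<|u|<1$. By induction it is meromorphic on $\Delta\setminus\{0\}$.

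Next we show that its poles stay away from $0$. Let $\Sigma$ be the set of non-zero geometric points of $\Delta$ at which $A_1$ or $A_1^{-1}$ has a pole. It is finite, by Weierstrass preparation. By \eqref{mahler}, a non-zero point $x\notin\Sigma$ is a pole of $\Omega$ if and only if $x^q$ is one. Let $y\ne0$ be a pole, and consider the $q^n$ solutions of $x^{q^n}=y$. Such an $x$ is a pole unless $x^{q^i}=z$ for some $z\in\Sigma$ and some $0\le i<n$. For a given $z$, the index $i$ is determined by valuations, so $z$ accounts for at most $q^i=q^nv_p(z)/v_p(y)$ solutions. On the other hand, $\lambda$ has at most $1/\nu$ zeros of any given valuation $\nu$, since $\varphi^j(E)$ has $ep^j$ zeros, all of valuation $1/(ep^j)$. For large $n$, all the poles among our solutions are zeros of $\lambda$. Thus
$$q^n-\sum_{z\in\Sigma}\frac{q^nv_p(z)}{v_p(y)}\le\frac{q^n}{v_p(y)},\qquad\text{that is,}\qquad v_p(y)\le1+\sum_{z\in\Sigma}v_p(z).$$

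So $\Omega$ is holomorphic on a small punctured disc. Let $|\ |_\rho$ be the Gauss norm of radius $\rho$. Since $A_1^{\pm1}$ are meromorphic at $0$, \eqref{mahler} gives a constant $c>0$ such that, for all small $\rho$,
$$\max(1,|\Omega|_{\rho^q})\le\rho^{-c}\max(1,|\Omega|_\rho).$$
Iterating, we get $|\Omega|_{\rho_n}=O(\rho_n^{-c})$ for $\rho_n=\rho^{q^n}$. By Cauchy's estimates, $\Omega$ has at most a pole at $0$.

Finally, \eqref{mahler} says that the differential module over $K_0((u))$ defined by $\Omega$ is isomorphic to its pull-back under $u\mapsto u^q$. This pull-back multiplies the irregularity by $q$, so the irregularity is zero. It also multiplies the exponents by $q$. Multiplication by $q$ therefore permutes the finite set of exponents modulo $\Z$, and they are all killed by some $q^j-1$ with $j\geq1$.
\end{proof}

By (T), we may replace $u$ by an $m$-th root, with $p\nmid m$, and pull back $A$ and $\Omega$. This turns $\lambda$ into the corresponding product for the new field. It is enough to prove (i) over that field. So we assume from now on that the exponents are integers.

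\begin{lem}\label{solution}
There is an invertible matrix $Y$ of meromorphic functions on $\Delta$ such that the matrix $A_0$ of $\varphi$ in the basis $\varepsilon Y$ lies in $\GL_d(K_0)$. Near the boundary of $\Delta$, the poles of $Y$ and $Y^{-1}$ are among the zeros of $\lambda$.
\end{lem}

\begin{proof}
Over $K_0((u))$, a regular connection with integral exponents has a basis $\varepsilon Y$ in which its matrix $N_0$ is constant and nilpotent. The $K_0$-span of this basis is the generalized kernel of $\nabla$. It is stable under $\varphi$, because $\nabla\varphi=p\varphi\nabla$. Therefore
\begin{equation}\label{Yeq}
A\varphi(Y)=YA_0,\qquad\partial Y=YN_0-\Omega Y,\qquad A_0\in\GL_d(K_0).
\end{equation}
In particular $Y$ is fixed by the operator $\mathcal T:Z\mapsto A_1(u)Z(u^q)(A_0^{(1)})^{-1}$.

Fix $\rho<1$ such that $A_1$ is holomorphic on $0<|u|\le\rho$. If $Z$ is holomorphic on $|u|\le\rho$ and vanishes to order at least $j$ at $0$, then $|Z(u^q)|_\rho\le\rho^{(q-1)j}|Z|_\rho$. So for large $j$, the operator $\mathcal T$ is a contraction on such matrices, and it strictly raises the order of formal matrices of order at least $j$. Write $Y=Y'+Y''$, with $Y'$ a Laurent polynomial and $Y''$ of order at least $j$. Then $\mathcal TY'-Y'=Y''-\mathcal TY''$ is convergent and has order at least $j$. It follows that
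$$Y''=\sum_{i\ge0}\mathcal T^i(\mathcal TY'-Y')$$
converges on $|u|\le\rho$. The equation $Y=\mathcal TY$ then extends $Y$ meromorphically to $\Delta$.

Let $x\ne0$ be a point where $\Omega$ is regular. If $Y$ had a pole at $x$, then $\partial Y$ would have a pole of higher order, contradicting \eqref{Yeq}. The same argument applies to $Y^{-1}$, which satisfies $\partial(Y^{-1})=Y^{-1}\Omega-N_0Y^{-1}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{mero}}

We finish the proof that (iii) implies (i). Choose a large multiple $\ell$ of $f$ and put $\rho=|\pi_\ell|$. We may assume that, on $\rho\le|u|<1$, the matrix $A$ is holomorphic and invertible, and that the poles of $Y^{\pm1}$ are among the zeros of $\lambda$.

Let $\mathcal N$ be the sheaf of meromorphic vectors on $\Delta$ generated by $\varepsilon$ at the points with $|u|\ge\rho$, and by $\varepsilon Y$ at the points with $|u|<\rho$. It differs from the free sheaf on $\varepsilon$ at finitely many points. So it is a vector bundle, and it is free by Lazard's theorem. In these local bases, the meromorphic map $\varphi^*\mathcal N\to\mathcal N$ has matrix
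$$A_0\ \text{ on }|u|<\rho,\qquad YA_0\ \text{ on }\rho\le|u|<\rho^{1/p},\qquad A\ \text{ on }\rho^{1/p}\le|u|<1 .$$
The zeros of $\lambda$ in the middle region are those of $E'(u)=E(u^{p^\ell})$. So this map is an isomorphism away from the zeros of $E'$. Moreover $\cR\otimes\mathcal N=\cR\otimes M^\dagger(V)$.

Now $E'$ is the Eisenstein polynomial of $\pi_\ell$, and by (W) we may regard $M(V)$ as the $\varphi$-module of $V$ for the pair $(K(\pi_\ell),\pi_\ell)$. For this pair, the Breuil--Kisin module of $\Z_p(-1)$ has matrix $\gamma E'$ with $\gamma\in\gS^*$. Multiply the Frobenius of $\mathcal N$ by $(\gamma E')^r$, with $r$ large. We obtain a free $\varphi$-module on $\Delta$ whose cokernel is killed by a power of $E'$, and whose extension to $\cR$ is $\cR\otimes M^\dagger(V(-r))$. By Theorem \ref{kisin} it descends to a module $\gM$ over $\gS$. By full faithfulness, $\cE^\dagger\otimes\gM\simeq M^\dagger(V(-r))$. So the lattices of $V(-r)$ have finite $E'$-height, and Theorem \ref{gao} shows that $V$ is semi-stable over some $K(\pi_j)$. This proves (i).

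Clearly (ii) implies (iii). Assume (i). Enlarging $m$, write $m=m'p^\ell$ with $p\nmid m'$ and $f\mid\ell$. Twist $V$ so that its weights are non-negative. By (T), (W) and Theorem \ref{kisin}, the space $\cE_v\otimes M(V)$, where $v^{m'}=u$, is spanned by a finitely generated $\varphi$-stable $W[[v]]$-module. This module is finitely generated over $\gS$. The projection $\frac1{m'}\Tr:\cE_v\to\cE$ commutes with $\varphi$. It maps this module to a finitely generated $\varphi$-stable $\gS$-module which spans $M(V)$. So (ii) holds. \qed

\subsection{Proof of Theorem \ref{converse}}

\begin{lem}\label{ss}
The restriction to $G_\pi$ of a semisimple $p$-adic representation of $G_K$ is semisimple.
\end{lem}

\begin{proof}
Let $\mathbf G\supset\mathbf G_\pi\supset\mathbf G_L$ be the Zariski closures of the images of $G_K$, $G_\pi$ and $G_L$. The group $\mathbf G$ is reductive and $\mathbf G_L$ is normal in it. The quotient is reductive and solvable, so its identity component is a torus. Hence an open subgroup of $\Gal(L/K)$ has abelian image in this quotient. The commutators of such a subgroup topologically generate an open group of translations. Together with $\Gal(L/K_\pi)$, these translations generate an open subgroup of $\Gal(L/K)$. So $\mathbf G_\pi$ has finite index in $\mathbf G$, and is reductive.
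\end{proof}

\paragraph{(a) implies (b).}
By Theorem \ref{mero}, some $V(-r)$ has finite height. Proposition \ref{glue} and Lemma \ref{stalk} give a polynomial matrix satisfying (b) for $V(-r)$. Divide it by the $r$-th power of the $1\times1$ matrix of $P(\Z_p(-1))$.

\paragraph{(b) implies (a).}
Choose $g\in W[u]\setminus pW[u]$, divisible by $u$, such that $A^{\pm1}$ have entries in $W[u,1/pg]$ and no exceptional $\zeta$ reduces into $U=\Spec k[u,1/g]$. We have $F_{nj,\zeta}=F_{n,\zeta}^j$ and $A^{(nj)}(\zeta)=A^{(n)}(\zeta)^j$. So, at the points of $U$, the matrix $A^{(n)}(\zeta)$ has the characteristic polynomial of $F_{n,\zeta}$. In particular its eigenvalues are units.

For large $c$, the matrix $p^cA$ defines an $F$-crystal on the perfection of $U$, whose slopes at every closed point are all equal to $c$. The locus where all slopes are at least $c$ is closed \cite[2.3.1]{Ka2}, so it contains the generic point. Also $\det A$ has Gauss valuation $0$, since its values at almost all $\zeta$ are units. Hence the generic slopes of $A$ are all zero.

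By the Dieudonn\'e--Manin theorem, the matrices $A\varphi(A)\cdots\varphi^j(A)$ are therefore bounded for the Gauss norm. The $\varphi$-orbits of the basis vectors thus span a $\varphi$-stable lattice over $W[u]_{(p)}$, on which $\det\varphi$ is a unit. After a change of basis over $K_0(u)$ and a further shrinking of $U$, we may assume that $A\in\GL_d(W[u,1/g])$.

Now $A$ defines a lisse sheaf $\mathcal G$ on $U$. By Lemma \ref{stalk}, the sheaves $\mathcal G[1/p]$ and $\kappa^*V$ have the same Frobenius traces. By Chebotarev's theorem they have the same semisimplification. Restrict them to the decomposition group at $0$. If $N_A$ denotes the $\varphi$-module over $\cF$ with matrix $A$, we find that
\begin{equation}\label{JH}
M(V)\ \text{ and }\ \cE\otimes N_A\ \text{ have the same Jordan--H\"older factors.}
\end{equation}
So every irreducible constituent of $V|_{G_\pi}$ is meromorphic. By Lemma \ref{ss}, $V|_{G_\pi}$ is their direct sum. Theorem \ref{mero} gives (a).

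\paragraph{The value at $0$.}
Consider a $\varphi$-module over $K_0((u))$ which has a $K_0[[u]]$-lattice $\mathcal L$ with $\varphi^*\mathcal L=\mathcal L$. Such a lattice is unique. Indeed, let $\mathcal L'$ be another one, and let $j$ be the least integer with $u^j\mathcal L\subset\mathcal L'$. Applying $\varphi^*$ shows that $pj$ is also the least such integer. So $j=0$, and we conclude by symmetry. The lattices induced by $\mathcal L$ on a $\varphi$-stable subspace and on the quotient have the same property. Hence the characteristic polynomial of $\varphi^f$ on $\mathcal L/u\mathcal L$ is an invariant of the module, multiplicative in exact sequences.

If $A$ is defined and invertible at $0$, this invariant of $K_0((u))\otimes N_A$ is the characteristic polynomial of $A^{(1)}(0)$. By \eqref{JH} and Lemma \ref{plus}, the Jordan--H\"older factors of $N_A$ depend only on $V$. So this polynomial is the same for all such matrices $A$ satisfying (b). When $V$ is semi-stable, Theorem \ref{main}, applied to a Tate twist of $V$ and to $\Q_p(-1)$, provides one for which $A(0)$ is a matrix of $\varphi$ on $\Dst(V)$. \qed

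\end{document}
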